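# The hashing bound is the quantum capacity of low-noise Pauli channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the qubit depolarizing channel with error probability $p\le0.044$ has quantum capacity exactly $1-h(p)-p\log_23$. The hashing bound is also the capacity of every qubit Pauli channel with error probability at most $0.03$. In each finite dimension, every channel sufficiently close to the identity has a single-letter quantum capacity. The proof extends the syndrome-entropy converse for classical LDPC codes to arbitrary quantum codes.

## 1. Background and results

Logarithms are base two. We write $h$, $H$, $S$ and $D$ for binary, Shannon, von Neumann and relative entropy.

A channel $\mathcal N$ with Stinespring isometry $V:A\to B\otimes E$ has complement $\mathcal N^c(Y)=\operatorname{tr}_BVYV^*$ and coherent information $I_c(\rho,\mathcal N)=S(\mathcal N(\rho))-S(\mathcal N^c(\rho))$. By the Lloyd–Shor–Devetak theorem [2], its quantum capacity is
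$$Q(\mathcal N)=\sup_n\frac1n\max_\rho I_c(\rho,\mathcal N^{\otimes n}).$$
The $n=1$ term is denoted $Q^{(1)}(\mathcal N)$.

Let $W_0=I,W_1,W_2,W_3$ be the Pauli matrices, with indices identified with $\mathbb F_2^2$. A Pauli channel is $Y\mapsto\sum_gp_gW_gYW_g$, and its error probability is $p=1-p_0$. The depolarizing channel $\mathcal D_p$ has $p_1=p_2=p_3=p/3$.

Bennett, DiVincenzo, Smolin and Wootters [3] proved the *hashing bound* $Q\ge1-H(\mathbf p)$ in 1996. Determining $Q(\mathcal D_p)$ has been open since then (see [5] for its status in 2026). To my knowledge, its value was not known at any $p>0$ at which it is positive.

### Best previous results

- **High noise.** Degenerate codes beat hashing near $p\approx0.1893$, where the hashing rate vanishes [4]. Ahmed et al. [5] obtain positive capacity up to $p\approx0.2029$.
- **Low noise.** Upper bounds come from symmetric side channels [6], approximate degradability [7] and flagged extensions [8]. Leditzky, Leung and Smith [9] proved $Q(\mathcal D_p)=1-H(\mathbf p)+O(p^2\log\frac1p)$. For channels $\varepsilon$-close to the identity, they proved $Q=Q^{(1)}+O(\varepsilon^{3/2}\log\frac1\varepsilon)$.
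- **Exact formulas.** The equality $Q=Q^{(1)}$ holds for degradable channels [10] and under weaker channel orders [11, 12]. These conditions force $Q(\mathcal N^c)=0$. They do not apply here, because Leung and Watrous [13] proved $Q(\mathcal D_p^c)>0$ for $0<p\le3/4$.
- **Stabilizer codes.** Even in this class, the recent converses are regularized [14] or exceed the hashing rate [15]. Delfosse and Zémor [16] showed that bounded-weight stabilizer codes cannot reach the erasure capacity, and asked for an extension of their approach to depolarizing noise.

### New results

**Theorem 1.** For $0\le p\le0.044$,
$$Q(\mathcal D_p)=1-h(p)-p\log3 .$$
Every qubit Pauli channel with $p\le0.03$ has $Q=1-H(\mathbf p)$.

**Theorem 2.** For each $d\ge2$ there is $\varepsilon_d>0$ such that every channel on $d\times d$ matrices with $\|\mathcal N-\mathrm{id}\|_\diamond\le\varepsilon_d$ satisfies $Q(\mathcal N)=Q^{(1)}(\mathcal N)$.

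These theorems place no restriction on the code. For stabilizer codes we prove more.

**Theorem 3.** Suppose an $[[n,k]]$ stabilizer code of rate $R=k/n\in(0,1)$ has entanglement fidelity $1-\epsilon$ over $\mathcal D_p^{\otimes n}$ under some decoder. Put
$$\lambda=1-\tfrac{4p}3,\qquad \gamma=1-H(\mathbf p)-(1-2\epsilon)R+\tfrac1n .$$

(a) If $0<p\le0.1$, then $\gamma\ge0$. So stabilizer codes cannot beat hashing in this range.

(b) If $0<p\le0.044$ and the stabilizer has $n-k$ independent generators of mean weight $w$, then
$$\gamma\ \ge\ \frac{1-R}{2}\left[1-h\Big(\frac{1-\lambda^w}{2}\Big)\right]\ \ge\ \frac{(1-R)\lambda^{2w}}{4\ln2}.$$
So approaching capacity within $\gamma$ requires mean weight $\Omega(\log\frac1\gamma)$.

**Corollary 4.**

(a) For $\mathbf p$ as in Theorem 1, the Bell-diagonal state with weights $\mathbf p$ has one-way distillable entanglement $1-H(\mathbf p)$.

(b) For $0<p\le0.044$, the private capacity is $P(\mathcal D_p)=Q(\mathcal D_p)+Q(\mathcal D_p^c)>Q(\mathcal D_p)$.

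(c) For $0<p\le0.044$ and the qubit 50% erasure channel $\mathcal E$, we have $Q(\mathcal D_p\otimes\mathcal E)>Q(\mathcal D_p)+Q(\mathcal E)$.

## 2. The syndrome deficit for arbitrary quantum codes

Our starting point is Sason's converse for classical LDPC codes [1], which develops an argument of Gallager. A code falls short of capacity by at least the *entropy deficit of its syndrome*. Sason controls this deficit through channel moments that multiply across coordinates, and reduces them all to the second moment.

The quantum version has an additional term of the opposite sign. Fix an invertible state $\tau$ on $A$, and put $\sigma_B=\mathcal N(\tau)$ and $\sigma_E=\mathcal N^c(\tau)$. Restrict $B$ and $E$ to the supports of these states, which contain the supports of all outputs. For a state $\rho$ on $A^{\otimes n}$, define
$$D_B=D\big(\mathcal N^{\otimes n}(\rho)\,\big\|\,\sigma_B^{\otimes n}\big),\qquad D_E=D\big((\mathcal N^c)^{\otimes n}(\rho)\,\big\|\,\sigma_E^{\otimes n}\big).$$

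Call $\tau$ *stationary* if $(\mathcal N^c)^*(\log\sigma_E)-\mathcal N^*(\log\sigma_B)=cI$ for a scalar $c$. Taking the expectation in $\tau$ gives $c=I_c(\tau,\mathcal N)$. An invertible maximizer of $I_c(\cdot,\mathcal N)$ is stationary, because its derivative vanishes in every traceless direction.

Since $\log\sigma^{\otimes n}$ is a sum of single-site terms, a stationary $\tau$ gives
$$I_c(\rho,\mathcal N^{\otimes n})=nI_c(\tau,\mathcal N)-D_B+D_E. \tag{1}$$

For a Pauli channel, $\tau=I/2$ and a stabilizer code, $D_B$ is exactly the syndrome deficit (Section 6). The term $D_E$ is the gain from degeneracy. We will prove $D_E\le D_B$ for *every* input by comparing second moments one coordinate at a time.

## 3. A single-site criterion

A *form* on a system is a positive semidefinite quadratic form on its real vector space of Hermitian operators. Tensor products of forms are defined through the associated bilinear forms, using $\mathrm{Herm}(K\otimes L)=\mathrm{Herm}(K)\otimes_{\mathbb R}\mathrm{Herm}(L)$.

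For an invertible state $\sigma$, put
$$q_\sigma(Y)=\operatorname{tr}\big(\sigma^{-1/2}Y\sigma^{-1/2}Y\big).$$
Then $q_{\sigma^{\otimes m}}=q_\sigma^{\otimes m}$.

Call a form *measured* if it is a finite sum $\sum_j(\operatorname{tr}K_jY)^2$ with every $K_j\ge0$. Tensor products of measured forms are measured.

**Lemma 5.** Let $a,b$ be forms on the same system.

(i) If $a\le b$ on all Hermitian operators, then $a^{\otimes m}\le b^{\otimes m}$ on all Hermitian operators.

(ii) If $a,b$ are measured and $a\le b$ on positive semidefinite operators, then $a^{\otimes m}\le b^{\otimes m}$ on positive semidefinite operators.

*Proof.* Part (i) is monotonicity of tensor powers of positive semidefinite matrices.

For (ii), let $c(Y)=\sum_j(\operatorname{tr}K_jY)^2$ be a measured form on a second system, and let $X\ge0$ act on both systems. Each $X_j=\operatorname{tr}_2[(I\otimes K_j)X]$ is positive semidefinite. Hence
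$$(a\otimes c)(X)=\sum_ja(X_j)\le\sum_jb(X_j)=(b\otimes c)(X).$$
Now replace $a$ by $b$ one site at a time. At each step, the form on the other sites is measured. ∎

The conditioning in (ii) is familiar from multiplicativity proofs for entanglement-breaking maps [18]. The next lemma is standard typicality.

**Lemma 6.** Let $\alpha,\sigma$ be states with $\sigma$ invertible, and let $D=D(\alpha\|\sigma)$.

(i) For each $\delta>0$ there are contractions $G_N$ such that
$$G_N\alpha^{\otimes N}G_N^*\le2^{N(D+2\delta)}\sigma^{\otimes N},$$
and $\|G_N\Psi_NG_N^*-\Psi_N\|_1\to0$ for any states $\Psi_N$ extending $\alpha^{\otimes N}$.

(ii) If Hermitian operators $\omega_N$ satisfy $\|\omega_N-\alpha^{\otimes N}\|_1\to0$, then
$$\liminf_N\tfrac1N\log q_{\sigma^{\otimes N}}(\omega_N)\ge D.$$

*Proof.* Put $s=S(\alpha)$ and $c=-\operatorname{tr}\alpha\log\sigma$, so that $D=c-s$. Write $\Sigma=\sigma^{\otimes N}$.

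Let $\Pi_1$ be the spectral projector of $\alpha^{\otimes N}$ for $[2^{-N(s+\delta)},2^{-N(s-\delta)}]$. Let $\Pi_2$ be that of $\Sigma$ for $[2^{-N(c+\delta)},2^{-N(c-\delta)}]$. By the law of large numbers, $\operatorname{tr}\Pi_i\alpha^{\otimes N}\to1$ for $i=1,2$.

Set $G_N=\Pi_2\Pi_1$. For any purifications $\psi_N$ of $\alpha^{\otimes N}$, both $\|G_N\psi_N-\psi_N\|$ and $\|G_N^*\psi_N-\psi_N\|$ tend to zero. Also
$$G_N\alpha^{\otimes N}G_N^*\le2^{-N(s-\delta)}\Pi_2\le2^{N(D+2\delta)}\Sigma.$$
This proves (i).

For (ii), let $T=G_NG_N^*$. Then $0\le T\le I$ and $\operatorname{tr}T\omega_N\to1$. Moreover
$$\operatorname{tr}T\Sigma\le2^{-N(c-\delta)}\operatorname{tr}\Pi_1\le2^{-N(D-2\delta)}.$$
By Cauchy–Schwarz,
$$(\operatorname{tr}T\omega_N)^2\le q_\Sigma(\omega_N)\operatorname{tr}(\Sigma^{1/2}T\Sigma^{1/2}T)\le q_\Sigma(\omega_N)\operatorname{tr}T\Sigma.$$
Let $N\to\infty$ and then $\delta\to0$. ∎

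**Proposition 7.** Suppose measured forms $a$ on $A$ and $b$ on $B$, and a number $\kappa>0$, satisfy the following.

- **(A)** $q_{\sigma_E}(\mathcal N^c(Y))\le a(Y)$ for all Hermitian $Y$ on $A$.
- **(B)** $a(V^*XV)\le b(\operatorname{tr}_EX)$ for all states $X$ on $B\otimes E$.
- **(C)** For all $m$ and $M\ge1$, we have $b^{\otimes m}(Y)\le M^\kappa$ whenever $0\le Y\le M\sigma_B^{\otimes m}$ and $\operatorname{tr}Y\le1$.

Then $D_E\le\kappa D_B$ for every $n$ and every state $\rho$ on $A^{\otimes n}$. Condition (C) holds with $\kappa=1$ if $b\le q_{\sigma_B}$ on Hermitian operators.

*Proof.* The forms $X\mapsto a(V^*XV)$ and $X\mapsto b(\operatorname{tr}_EX)$ are measured, since $VKV^*$ and $K\otimes I$ are positive semidefinite when $K$ is. By homogeneity, (B) holds for all $X\ge0$.

Apply Lemma 5(i) to (A) and Lemma 5(ii) to (B). With $U=V^{\otimes m}$, every $X\ge0$ on $(B\otimes E)^{\otimes m}$ satisfies
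$$q_{\sigma_E^{\otimes m}}\big((\mathcal N^c)^{\otimes m}(U^*XU)\big)\le a^{\otimes m}(U^*XU)\le b^{\otimes m}(\operatorname{tr}_{E^m}X). \tag{2}$$

Fix $n$, $\rho$ and $\delta>0$. Let $m=nN$ and $\Psi_N=U\rho^{\otimes N}U^*$. Apply Lemma 6(i) to the pair $\mathcal N^{\otimes n}(\rho)$, $\sigma_B^{\otimes n}$, and set
$$X_N=(G_N\otimes I_{E^m})\Psi_N(G_N^*\otimes I_{E^m}).$$
Then $\operatorname{tr}X_N\le1$ and $\operatorname{tr}_{E^m}X_N\le2^{N(D_B+2\delta)}\sigma_B^{\otimes m}$. By (C), the right side of (2) at $X_N$ is at most $2^{\kappa N(D_B+2\delta)}$.

Next, $\|X_N-\Psi_N\|_1\to0$ and $U^*\Psi_NU=\rho^{\otimes N}$. Therefore $\omega_N=(\mathcal N^c)^{\otimes m}(U^*X_NU)$ has vanishing trace distance from $[(\mathcal N^c)^{\otimes n}(\rho)]^{\otimes N}$. Lemma 6(ii) and (2) give $D_E\le\kappa(D_B+2\delta)$. Let $\delta\to0$.

For the last assertion, Lemma 5(i) gives $b^{\otimes m}(Y)\le q_{\sigma_B^{\otimes m}}(Y)\le M\operatorname{tr}Y$. ∎

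Condition (B) concerns all states on $B\otimes E$, including those outside the range of $V$. This is what lets us truncate the receiver's output and pull the result back to the input. Projection onto the range of $V$ is also central to [17], where it serves a different purpose.

## 4. Pauli channels: proof of Theorem 1

The case $p=0$ is trivial, so assume $p>0$. Take
$$V=\sum_{g:\,p_g>0}\sqrt{p_g}\,W_g\otimes|g\rangle,\qquad\tau=I/2.$$
Then $\mathcal N^c(Y)_{gg'}=\sqrt{p_gp_{g'}}\operatorname{tr}(W_gYW_{g'})$, $\sigma_B=I/2$ and $\sigma_E=\operatorname{diag}(p_g)$. Since $(\mathcal N^c)^*(\log\sigma_E)=-H(\mathbf p)I$, the state $\tau$ is stationary, with $I_c(\tau,\mathcal N)=1-H(\mathbf p)$.

For $j=1,2,3$, define $\lambda_j$ by $\mathcal N^*(W_j)=\lambda_jW_j$, and define the Bhattacharyya constants
$$\beta_j=\sum_g\sqrt{p_gp_{g+j}}.$$
Put $s=\beta_1+\beta_2+\beta_3$, $\beta=\max_j\beta_j$ and $\ell=\min_j\lambda_j$. We verify Proposition 7 under the conditions
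$$0<\beta<\ell,\qquad s+\frac{2(1-\ell^2)\beta}{1-\beta/\ell}\le\ell^2. \tag{3}$$

**The forms.** Writing $y_g=\operatorname{tr}W_gY$, set
$$a(Y)=y_0^2+\sum_j\beta_jy_j^2,\qquad b(Y)=y_0^2+\sum_j\frac{\beta_j}{s}y_j^2.$$
If $c_j\ge0$ and $\sum_jc_j\le1$, then
$$y_0^2+\sum_jc_jy_j^2=\Big(1-\sum_jc_j\Big)y_0^2+\sum_{j,\pm}\frac{c_j}2\big(\operatorname{tr}(I\pm W_j)Y\big)^2$$
is measured. Since (3) gives $s\le1$, both $a$ and $b$ are measured.

**Conditions (A) and (C).** We have
$$q_{\sigma_E}(\mathcal N^c(Y))=\sum_{g,g'}\sqrt{p_gp_{g'}}\,y_{g+g'}^2=a(Y).$$
Also $b(Y)\le\sum_gy_g^2=q_{I/2}(Y)$, so (C) holds with $\kappa=1$.

**Condition (B).** Let $X$ be a state on $B\otimes E$. Put
$$\Pi=VV^*,\quad r=\operatorname{tr}\Pi X,\quad f_j=\operatorname{tr}(W_jV^*XV),\quad t_j=\operatorname{tr}\big((W_j\otimes I)X\big).$$
Positivity of $V^*XV$ gives $|f|\le r$. Define
$$F=\sum_j\beta_jf_j^2,\qquad J=\sum_j\frac{\beta_j}st_j^2,\qquad u=r(1-r).$$
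We must show $r^2+F\le1+J$.

For $v\in\mathbb R^3$, let $O=\sum_jv_jW_j\otimes I$. Then $O^2=|v|^2I$ and $V^*OV=\sum_jv_j\lambda_jW_j$. Hence
$$\|(I-\Pi)O\Pi\|^2=\|V^*O^2V-(V^*OV)^2\|=\sum_jv_j^2(1-\lambda_j^2)\le(1-\ell^2)|v|^2.$$
Expand $\operatorname{tr}OX=v\cdot t$ into four blocks with respect to $\Pi$. Using $\|\Pi X(I-\Pi)\|_1\le\sqrt u$, we obtain
$$\sum_jv_j\lambda_jf_j\le v\cdot t+2\sqrt{1-\ell^2}\,|v|\sqrt u+|v|(1-r). \tag{4}$$

Choose $v_j=2\beta_jf_j/\lambda_j$, and write $\theta=\beta/\ell<1$. The left side of (4) is $2F$. We have $|v|^2\le4\beta F/\ell^2$ and $|v|\le2\theta r$. By Cauchy–Schwarz and AM–GM, the three terms on the right satisfy
$$v\cdot t\le\frac2\ell\sqrt{sFJ}\le J+\frac{s}{\ell^2}F,$$
$$2\sqrt{1-\ell^2}\,|v|\sqrt u\le2(1-\theta)u+\frac{2(1-\ell^2)\beta}{\ell^2(1-\theta)}F,$$
$$|v|(1-r)\le2\theta u.$$
Adding these and using (3) gives $2F\le J+2u+F$. Since $2u\le1-r^2$, condition (B) follows.

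Thus (3) implies $D_E\le D_B$. By (1), $I_c(\rho,\mathcal N^{\otimes n})\le n(1-H(\mathbf p))$ for every $n$ and $\rho$, with equality at the maximally mixed state. So $Q=1-H(\mathbf p)$.

**Checking (3) for $\mathcal D_p$.** Here $\ell=1-4p/3$, and
$$\beta_1=\beta_2=\beta_3=2\sqrt{p(1-p)/3}+2p/3.$$
For $p\le0.044$, monotonicity gives $\ell\ge0.9413$ and $\beta\le0.2662$. The left side of the second condition in (3) is therefore at most
$$0.7986+\frac{2(0.114)(0.2662)}{0.717}<0.884<0.886<\ell^2.$$

**Checking (3) for any Pauli channel with $p\le0.03$.** Here $\ell\ge1-2p\ge0.94$ and $\beta\le2\sqrt p+p\le0.377$. Moreover
$$s=\Big(\sum_g\sqrt{p_g}\Big)^2-1\le\big(\sqrt{1-p}+\sqrt{3p}\big)^2-1\le0.651.$$
The left side is at most $0.651+0.147<0.88<\ell^2$. This proves Theorem 1. ∎

## 5. All low-noise channels: proof of Theorem 2

If the theorem fails, there is a sequence of counterexamples $\mathcal N_i\to\mathrm{id}$. Choose dilations with environment $\mathbb C^{d^2}$, and pass to a subsequence along which they converge. The limit dilates the identity, so it has the form $\psi\mapsto\psi\otimes e$.

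Consequently $\mathcal N_i^c$ tends to a constant channel with pure output, and $I_c(\cdot,\mathcal N_i)\to S(\cdot)$ uniformly. Any maximizers $\tau_i$ of $I_c(\cdot,\mathcal N_i)$ therefore tend to $I/d$.

Put $\nu=1/(4d^2)$ and $\mu=1/(16d^2+36)$. Fix a large $i$ and drop the index. Then $\tau\ge I/(2d)$, the state $\sigma_B$ has rank $d$, and every traceless Hermitian $\Delta$ satisfies
$$\|\mathcal N(\Delta)\|_2\ge\tfrac12\|\Delta\|_2,\qquad\|\mathcal N^c(\Delta)\|_1\le\frac{\mu}{2d}\|\Delta\|_2. \tag{5}$$
In particular $\tau$ is stationary. As before, restrict $E$ to the support of $\sigma_E$.

**The forms.** For a state $\omega$ and $0\le c\le\nu$, define
$$m_{\omega,c}(Y)=(\operatorname{tr}Y)^2+c\,\|Y-(\operatorname{tr}Y)\omega\|_2^2.$$
Let $(\Gamma_j)_{j=1}^{d^2}$ be an orthonormal Hermitian basis, and set $L_j=\Gamma_j-\operatorname{tr}(\Gamma_j\omega)I$. Then
$$m_{\omega,c}(Y)=\frac1{2d^2}\sum_{j,\pm}\big(\operatorname{tr}(I\pm d\sqrt c\,L_j)Y\big)^2.$$
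This form is measured because $\|L_j\|\le2$ and $d\sqrt c\le\frac12$. Take $a=m_{\tau,\mu}$ and $b=m_{\sigma_B,\nu}$.

**Condition (C).** For traceless $\Delta$,
$$q_\sigma(y\sigma+\Delta)=y^2+q_\sigma(\Delta). \tag{6}$$
Since $\sigma_B\le I$, we have $q_{\sigma_B}(\Delta)\ge\|\Delta\|_2^2$. Thus $b\le q_{\sigma_B}$.

**Condition (A).** From $\pm\Delta\le2d\|\Delta\|_2\,\tau$ we get
$$\|\sigma_E^{-1/2}\mathcal N^c(\Delta)\sigma_E^{-1/2}\|\le2d\|\Delta\|_2.$$
Hölder's inequality and (5) give $q_{\sigma_E}(\mathcal N^c(\Delta))\le\mu\|\Delta\|_2^2$. Together with (6), this is (A).

**Condition (B).** For a state $X$ on $B\otimes E$, put
$$Y=V^*XV,\quad r=\operatorname{tr}Y,\quad\Delta=Y-r\tau,\quad t=\|\operatorname{tr}_EX-\sigma_B\|_2.$$
With $\Pi=VV^*$, we have $\mathcal N(Y)=\operatorname{tr}_E\Pi X\Pi$. The gentle measurement inequality gives $\|X-\Pi X\Pi\|_1\le2\sqrt{1-r}$. Hence
$$\|\mathcal N(\Delta)\|_2\le t+2\sqrt{1-r}+(1-r)\le t+3\sqrt{1-r}.$$
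By (5) and Cauchy–Schwarz,
$$\|\Delta\|_2^2\le4(\nu^{-1}+9)(\nu t^2+1-r)=\mu^{-1}(\nu t^2+1-r).$$
Therefore
$$a(Y)\le r^2+1-r+\nu t^2\le1+\nu t^2=b(\operatorname{tr}_EX).$$

Proposition 7 and (1) now give $Q(\mathcal N)=I_c(\tau,\mathcal N)=Q^{(1)}(\mathcal N)$, a contradiction. ∎

## 6. Stabilizer codes: proof of Theorem 3

Let $\rho$ be the normalized code projector. Decoding cannot increase coherent information. Twirling the decoded state and its reference cannot increase it either, and produces an isotropic state of fidelity $1-\epsilon$. Thus $I_c(\rho,\mathcal D_p^{\otimes n})\ge k-h(\epsilon)-2k\epsilon$. By (1),
$$n\gamma\ge D_B-D_E. \tag{7}$$

The channel output is a mixture of orthogonal syndrome sectors, each maximally mixed of dimension $2^k$. Therefore
$$D_B=n-k-H(\text{syndrome}). \tag{8}$$

### Part (b)

We use quantum hypercontractivity [19] in the following form. For Hermitian $f=\sum_g\hat f_gW_g$ on $m$ qubits, with $|g|$ the weight of the Pauli string $g$,
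$$\sum_g3^{-|g|}\hat f_g^{\,2}\le\big(2^{-m}\operatorname{tr}|f|^{4/3}\big)^{3/2}.$$

For $\mathcal D_p$, the form $b$ of Section 4 has $\beta_j/s=1/3$. With $f=2^mY$, the left side is thus $b^{\otimes m}(Y)$. If $0\le f\le MI$ and $2^{-m}\operatorname{tr}f\le1$, the right side is at most $M^{1/2}$. So (C) holds with $\kappa=\frac12$, and $D_E\le D_B/2$.

We finish as in [1]. A generator of weight $w_i$ has a syndrome bit of entropy $h((1-\lambda^{w_i})/2)$. The expansion
$$1-h\Big(\frac{1-\lambda^x}2\Big)=\frac1{2\ln2}\sum_{j\ge1}\frac{\lambda^{2jx}}{j(2j-1)}$$
shows that the left side is convex in $x$. Subadditivity of entropy in (8) and Jensen's inequality give
$$D_B\ge(n-k)\left[1-h\Big(\frac{1-\lambda^w}2\Big)\right].$$
Combine this with (7) and $D_E\le D_B/2$. Keeping only the first term of the series gives the second inequality in (b).

### Part (a)

Let $\mathcal S\subseteq(\mathbb F_2^2)^n$ be the stabilizer. Let $\mathcal S_T$ be its subgroup supported in $T\subseteq[n]$. With $\beta$ as in Section 4, set $\eta=\log_4(1+3\beta)$, and include each site in $T$ independently with probability $\eta$. By (7), it suffices to prove
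$$D_E\ \le\ \log\sum_{g\in\mathcal S}\beta^{|g|}\ \le\ \mathbb E\log|\mathcal S_T|\ \le\ D_B. \tag{9}$$

**First inequality.** Lemma 6(ii), applied to exact tensor powers, gives $D(\alpha\|\sigma)\le\log q_\sigma(\alpha)$. Use the identity $q_{\sigma_E}\circ\mathcal N^c=a$ from Section 4, which holds for all $p$, and $(\operatorname{tr}W_g\rho)^2=\mathbf 1[g\in\mathcal S]$.

**Second inequality.** This is a version of Samorodnitsky's inequality [20]. For $x\in[0,1]^n$, put
$$Z(x)=\sum_{g\in\mathcal S}\ \prod_{i:\,g_i\ne0}x_i.$$
This is the expectation of $|\mathcal S_{T'}|$ when site $i$ belongs to $T'$ independently with probability $x_i$. Adding one site multiplies $|\mathcal S_{T'}|$ by a factor between $1$ and $4$. Hence $z=Z|_{x_i=1}/Z|_{x_i=0}$ lies in $[1,4]$.

The function $\log(1-\beta+\beta z)$ is convex in $\log z$, and equals $\eta\log z$ at $z=1$ and $z=4$. It follows that
$$\log Z|_{x_i=\beta}\le(1-\eta)\log Z|_{x_i=0}+\eta\log Z|_{x_i=1}.$$
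Apply this at every site.

**Third inequality.** Put $\phi(x)=(1+x)\ln(1+x)-x$. For $x\ge-1$, Taylor's formula gives
$$\phi(\lambda x)=x^2\int_0^1\frac{(\lambda-t)_+}{1-t}\cdot\frac{1-t}{1+tx}\,dt\ \ge\ \phi(-\lambda)\,\phi(x).$$
The last step is Chebyshev's integral inequality, since both factors are nonincreasing in $t$.

For $p\le0.1$, monotonicity gives $\phi(-\lambda)\ge0.598>0.582\ge\eta$. Let $u$ be uniform on $\mathbb F_2^2$, and let $\pi$ be any distribution on it. Averaging over $x=4\pi(g)-1$ gives
$$D\big(\lambda\pi+(1-\lambda)u\,\big\|\,u\big)\ge\eta D(\pi\|u). \tag{10}$$
The two sides are output relative entropies for two classical channels. The first adds the Pauli error. The second erases its input with probability $1-\eta$.

This comparison tensorizes. Replace one channel at a time, use the chain rule, and apply (10) to the conditional law of that input given all other outputs.

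Now let $U$ be uniform on the symplectic dual $\mathcal S^\perp$, and let $e$ be the independent Pauli error. The tensorized inequality reads
$$2n-H(U+e)\ge\mathbb E\big[2|T|-H(U_T)\big].$$
The left side is $D_B$ by (8), because $H(U+e)=n+k+H(\text{syndrome})$. The right side is $\mathbb E\log|\mathcal S_T|$, because the projection of $\mathcal S^\perp$ onto $T$ is the dual of $\mathcal S_T$. This proves (9). ∎

## 7. Proof of Corollary 4

**(a)** The one-way distillable entanglement of a Bell-diagonal state equals the quantum capacity of the corresponding Pauli channel [3]. Apply Theorem 1.

**(b)** By [2], $P$ is the regularized maximum, over ensembles with mean $\bar\rho$, of
$$I_c(\bar\rho,\mathcal D_p^{\otimes n})+\sum_x\pi_xI_c\big(\rho_x,(\mathcal D_p^c)^{\otimes n}\big).$$
Hence $P\le Q(\mathcal D_p)+Q(\mathcal D_p^c)$, as observed in [21].

Conversely, take the uniform ensemble of Pauli conjugates of any state. Its mean is maximally mixed, and its members have equal coherent information. This gives $P\ge1-H(\mathbf p)+Q(\mathcal D_p^c)$. Theorem 1 makes the two bounds equal, and $Q(\mathcal D_p^c)>0$ by [13].

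**(c)** We use a logarithmic singularity of the entropy, as in [13, 22]. Let $\Phi_{AA'}$ be a Bell state, and consider
$$\sqrt{1-\delta}\,|0\rangle_F\,\Phi_{AA'}+\sqrt\delta\,|1\rangle_F\,(W_3\otimes I)\Phi_{AA'}.$$
Send $A$ through $\mathcal D_p$ and $F$ through $\mathcal E$. The coherent information is
$$\tfrac12[S(BF)-S(E)]+\tfrac12[S(B)-S(BA')].$$

The marginal on $A$ is $I/2$, so $S(B)=1$ and $S(E)=H(\mathbf p)$. The state on $BA'$ is Bell-diagonal with weights $(1-\delta)p_g+\delta p_{g+3}$, so $S(BA')=H(\mathbf p)+O(\delta)$.

In the state on $BF$, the system $B$ is a uniform classical bit. Each conditional state of $F$ has determinant $(1-\lambda^2)\delta(1-\delta)$. The coherent information is therefore
$$1-H(\mathbf p)+\tfrac12(1-\lambda^2)\,\delta\log\tfrac1\delta+O(\delta).$$
For small $\delta$, this exceeds $1-H(\mathbf p)=Q(\mathcal D_p)$. Since $Q(\mathcal E)=0$, the claim follows. ∎

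## 8. Concluding remarks

Corollary 4(c) shows that degradable extensions cannot prove Theorem 1. If $\mathcal D_p$ is a post-processing of a degradable channel $\mathcal M$, then
$$Q(\mathcal M)=Q(\mathcal M\otimes\mathcal E)\ge Q(\mathcal D_p\otimes\mathcal E)>1-H(\mathbf p).$$

Combined with the general strong converse [17], Theorem 1 implies that fidelity decays exponentially at every rate above hashing in the stated ranges.

The constants $0.044$, $0.03$ and $0.1$ are not claimed to be optimal. The value of $Q(\mathcal D_p)$ at larger noise, and the exact point where hashing stops being optimal, remain open.
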